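\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Smooth implosion without self-similarity\\ for the isentropic Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Going beyond the radial self-similar implosions of Merle, Rapha\"el, Rodnianski and Szeftel, we show that an implosion of the isentropic Euler equations from $C^\infty$ data without vacuum need be neither asymptotically self-similar nor asymptotically radial. In dimensions two and three, for every adiabatic exponent, we construct a smooth solution whose blow-up limits at a single point include radial self-similar solutions for a whole interval of similarity exponents, self-similar solutions with no spatial symmetry, and discretely self-similar solutions. Two obstacles stand in the way: (i) the available profiles have many unstable directions, and (ii) they are in general only finitely differentiable across the sonic cone. We remove the first by solving backward from the blow-up time, proving that every small scale-invariant perturbation of the final power law is attained by an implosion. We remove the second by making the solution pause, for longer and longer logarithmic times, near the critical exponent, where the regularity threshold diverges.
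\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

In this paper, we ask what a smooth gas flow can look like at a point of implosion, that is, a point at which density and velocity become infinite in finite time. Radial self-similar implosions go back to Guderley \cite{Gu}. Shock-free examples exist for a continuum of similarity exponents, but typically have limited regularity across the backward sonic cone of the singular point; see \cite{MRRS1,JT}. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2} discovered that, under a nondegeneracy condition on the adiabatic exponent, there are $C^\infty$ isentropic profiles for a {\it discrete} sequence of similarity exponents accumulating at a critical value. Further smooth profiles were found in \cite{BCG,SWWZ}. Implosions from non-radial data were constructed in \cite{CGSS,CCSV}; after rescaling, these converge to one of the smooth radial profiles. Recently, Chen, Shkoller and Vicol \cite{CSV} found a non-isentropic family with vanishing pressure at the center, again radial and self-similar.

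These results leave open whether smoothness of the data forces an isentropic implosion to approach a self-similar solution with one of the quantized exponents, and whether its asymptotic shape must be radial. Indeed, as Cicortas, Rodnianski and Sandine point out \cite{CRS}, no classification of singularities is available even for radial isentropic flow. We answer both questions in the negative. Along the way we obtain what are, to our knowledge, the first isentropic point implosions without vacuum that are self-similar but not radial, or discretely but not continuously self-similar. These have any prescribed finite regularity.

The mechanism is the following. Below a regularity threshold, perturbations concentrated near the sonic cone are amplified forward in time, as seen numerically in \cite{Bi} and used to produce shocks in \cite{CRS}. We show that, below the threshold, {\it all} localized perturbations decay {\it backward} in time. An implosion can therefore be steered by prescribing its state at the blow-up time, and in particular its exponent can be moved slowly up and down. Steering costs regularity at the initial time. However, an excursion of finite logarithmic duration costs only a finite factor in each Sobolev norm, while the threshold tends to infinity at the critical exponent. A long enough pause near that exponent pays for the excursion that follows it.

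Several ingredients have precedents. Constructing blow-up backward from the singular time, by compactness, goes back to Merle \cite{Me}. Our multiplier is a version of the red-shift vector field of Dafermos and Rodnianski \cite{DR}, used in a positive commutator argument with a regularity threshold as in Vasy \cite{Va}; backward constructions in the presence of a horizon appear in \cite{DHR}. The analogy between the sonic cone and a horizon, and the divergence of the threshold at the critical exponent, are from \cite{MRRS1,MRRS2}. We compare the time-$T$ map with its linearization by an energy estimate, as is done for viscous shocks in \cite{PYZ}; here that comparison loses a derivative, which the multiplier recovers. For semilinear wave equations, blow-up with oscillating rate was constructed at finite regularity in \cite{DHKS}, and smooth blow-up with a continuum of rates in \cite{Ka}.

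\medskip

{\bf Notation}: We set $B=\{|y|\le 3\}$ and $A=\{2\le |y|\le 3\}$, and fix a smooth radial cutoff $\chi$ equal to $1$ for $|y|\le2$ and supported in $|y|<3$. For a pair $f=(f_0,f_1)$ we put $|f|_{k,\Omega}=\|f_0\|_{H^k(\Omega)}+\|f_1\|_{H^{k-1}(\Omega)}$, and we write $\vp[t]=(\vp,\partial_t\vp)(t,\cdot)$. A solution is {\it of class $H^k$} if its space-time derivatives of order at most $k$ are continuous in time with values in $L^2_{\rm loc}$. The symbol $\partial^j$ stands for any space-time derivative of order $j$.

\subsection{Equations and assumptions}
Throughout, $d\in\{2,3\}$, $\gamma>1$, and $\ell=2/(\gamma-1)$. We consider
\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla(\rho^\gamma/\gamma)=0,\qquad x\in\R^d,
\end{equation}
with sound speed $c=\rho^{1/\ell}>0$. Our flows are irrotational. With
\[
u=\nabla\vp,\qquad \tfrac{\ell}{2}c^2=-\partial_t\vp-\tfrac12|\nabla\vp|^2,
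\]
system \eqref{euler} becomes the quasilinear wave equation
\begin{equation}\label{pot}
\partial_t^2\vp+2\nabla\vp\cdot\nabla\partial_t\vp+\nabla^2\vp(\nabla\vp,\nabla\vp)-c^2\Delta\vp=0 .
\end{equation}
It is invariant under $O(d)$ and under the two-parameter scaling
\[
(\cR_{\Lambda,L}\vp)(t,x)=\Lambda L^{-2}\vp(\Lambda t,Lx),
\]
which multiplies $u$ and $c$ by $\Lambda/L$ and acts in the induced way on data $\vp[0]$. The singularity will always be at $(t,x)=(0,0)$, and we call $\vp[0]$, defined for $x\ne0$, the {\it final data}.

We use freely the classical local theory for \eqref{pot}, in either direction of time \cite{Ho,Ma}: existence in class $H^k$ for $k\ge5$, uniqueness in domains of determinacy, and the {\it continuation estimate}. The latter bounds the $H^k$ norm over a finite time in terms of the $H^k$ norm of the data, the $C^2$ norm of the solution, and a positive lower bound for $c$.

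\subsection{Self-similar implosion}
Given an exponent $\beta$, introduce similarity variables by
\begin{equation}\label{ssv}
\vp(t,x)=(-t)^{\sigma}\Phi(\tau,y),\qquad \tau=-\log(-t),\quad y=x/(-t)^\beta,\quad r=|y|,
\end{equation}
and constants
\[
\sigma=2\beta-1,\qquad m=d\beta-\ell(1-\beta),\qquad a=m+\sigma .
\]
A solution is {\it self-similar} if $\Phi$ is independent of $\tau$, and {\it discretely self-similar} if $\Phi$ is periodic in $\tau$. The critical exponent, the reciprocal of the critical speed of \cite{MRRS1}, is
\[
\beta_*=\frac{\ell+\sqrt d}{\ell+d}\quad(\ell\le d),\qquad
\beta_*=\frac{(1+\sqrt\ell)^2}{(1+\sqrt\ell)^2+d-1}\quad(\ell>d).
\]
Note that $1/2<\beta_*<1$. We need the following facts about radial profiles. They are essentially contained in \cite{MRRS1}; we prove them in Appendix \ref{s:app} in order to cover the dependence on $\beta$ and the case $\ell=d$.

\begin{proposition}\label{p:prof}
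There are nonempty intervals $I_k=(\beta_*,\beta_k)$, $k\ge5$, with $(\beta_*,1)\supset I:=I_5\supset I_6\supset\cdots$, and radial self-similar solutions $\vp_\beta=(-t)^\sigma\Phi_\beta(y)$, $\beta\in I$, with the following properties. Here $c>0$ is the sound speed at $t=-1$, and $V$ denotes both the field $\beta y+\nabla\Phi_\beta$ and its radial component.
\begin{enumerate}
\item[(P1)] On $\{t\le0,\ |x|>(-t)^\beta\}$, the solution $\vp_\beta$ is smooth, has positive density, and depends continuously on $\beta$ together with all its derivatives.
\item[(P2)] The map $\beta\mapsto\Phi_\beta$ is continuous from $I_k$ to $C^{k+2}_{\rm loc}(\R^d)$.
\item[(P3)] $0\le V<c$ for $r<1$, and $V>c$ for $r>1$. At $r=1$ we have $\nabla\Phi_\beta\ne0$ and $\mu:=(V-c)'(1)>0$.
\item[(P4)] $m>0$, and $(2k-1)\mu<a$ for $\beta\in I_k$.
\end{enumerate}
\end{proposition}

The two components of the final data $f_\beta:=\vp_\beta[0]$ are multiples of $|x|^{2-1/\beta}$ and $|x|^{2-2/\beta}$.

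\subsection{Statement of the main results}
For $\beta\in I$, define the scale-invariant norm
\[
[f]_k=\sup_{\tau\in\R}|\cR_{e^{-\tau},e^{-\beta\tau}}f|_{k,A},
\]
and, in the variables \eqref{ssv}, put $\|\Psi(\tau)\|_{k,\Omega}=|(\Psi,\partial_\tau\Psi)(\tau)|_{k,\Omega}$. Our first theorem solves the final value problem.

\begin{theorem}\label{t:final}
Let $k\ge5$ and $\beta\in I_k$. There are $\eps=\eps_k(\beta)>0$ and $\delta,C>0$ with the following property. For every $f\in C^\infty(\R^d\setminus\{0\};\R^2)$ with $[f-f_\beta]_k\le\eps$, equation \eqref{pot} has a solution $\vp^f$ of class $H^k$ on $((-\infty,0]\times\R^d)\setminus\{(0,0)\}$, with positive density and final data $f$, such that
\[
\sup_{\tau\in\R}\|\Phi^f(\tau)-\Phi_\beta\|_{k,B}\le C[f-f_\beta]_k .
\]
It is the only solution of class $H^5$ with final data $f$ and $\sup_\tau\|\Phi(\tau)-\Phi_\beta\|_{5,B}\le\delta$. Its sound speed at $x=0$ is comparable to $(-t)^{\beta-1}$.
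\end{theorem}

\begin{corollary}\label{c:shapes}
For every $k\ge5$ and $\beta\in I_k$, the implosions $\vp^f$ include:
\begin{enumerate}
\item[(i)] self-similar solutions invariant under no nontrivial element of $O(d)$;
\item[(ii)] discretely self-similar solutions, radial or not, with any prescribed minimal period in $\tau$;
\item[(iii)] non-self-similar solutions whose profile rotates rigidly in $\tau$, at any prescribed nonzero angular velocity.
\end{enumerate}
\end{corollary}

A {\it blow-up limit} of $\vp$ is a limit in $C^2_{\rm loc}((-\infty,0)\times\R^d)$ of a sequence $\cR_{\Lambda_j,L_j}\vp$ with $\Lambda_j,L_j\to0$. Our main theorem says that a single smooth implosion can have any countable collection of the above solutions among its blow-up limits.

\begin{theorem}\label{t:main}
Let $d\in\{2,3\}$ and $\gamma>1$. Let $(\beta^i,f^i)$, $i=1,2,\dots$, be any sequence of exponents and final data as in Theorem \ref{t:final} with $k=5$. There are $t_0>0$ and a solution
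\[
\vp\in C^\infty\big(([-t_0,0]\times\R^d)\setminus\{(0,0)\}\big)
\]
of \eqref{pot}, with $\rho>0$ and with $(\rho,u)=(1,0)$ for large $|x|$, such that:
\begin{enumerate}
\item[(i)] each of $c(t,0)$, $\|c(t)\|_{L^\infty}$ and $\|u(t)\|_{L^\infty}$ equals $(-t)^{\beta_*-1+o(1)}$ as $t\uparrow0$;
\item[(ii)] $\vp_\beta$ is a blow-up limit of $\vp$ for every $\beta\in I$;
\item[(iii)] $\vp^{f^i}$ is a blow-up limit of $\vp$ for every $i$.
\end{enumerate}
If all $f^i$ are radial, then $\vp$ can be taken radial.
\end{theorem}

\begin{remark}
By (ii), the scale-invariant quantity $(-t)\,\partial_t\log c(t,0)$ accumulates, as $t\uparrow0$, at $1-\beta$ for every $\beta\in I$. Hence there is no choice of length scale $L(\Lambda)$ for which $\cR_{\Lambda,L(\Lambda)}\vp$ converges in $C^2_{\rm loc}$, as $\Lambda\to0$, to a flow with positive density. Asymptotic self-similarity thus fails even for smooth radial flows. By (iii) and Corollary \ref{c:shapes}, asymptotic radial symmetry fails for general smooth flows.
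\end{remark}

\begin{remark}
The proof uses no $C^\infty$ profile, no nondegeneracy condition on $\gamma$, and no numerical computation.
\end{remark}

\subsection{Discussion and open problems}
Theorem \ref{t:main} shows that a classification of smooth implosions by their blow-up limits must allow for an infinite-dimensional family of limits. In our examples, however, the excursions away from $\beta_*$ occupy a set of logarithmic times of density zero. We do not know whether a smooth implosion can stay away from the radial profiles for a positive fraction of logarithmic time, nor whether any of the solutions in Corollary \ref{c:shapes} is itself $C^\infty$. We make no claim of stability forward in time; in view of \cite{CRS}, one should expect instability to shock formation. Finally, the construction depends on solving backward, and so does not carry over as it stands to the Navier--Stokes equations.

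\section{Backward energy estimates}\label{s:energy}

In this section we show that the highest derivatives of a perturbation are damped backward in time; see Proposition \ref{p:damp}. Fix an exponent $\bar\beta$, and let $\rho,c,V,\sigma,m,a,\mu$ refer to $\Phi_{\bar\beta}$. Put $D=\partial_\tau+V\cdot\nabla$ and $\varpi=\rho/c^2$.

In the original variables, with $D_t=\partial_t+u\cdot\nabla$, the linearized mass equation reads $\rho D_t(c^{-2}D_t\psi)=\dv(\rho\nabla\psi)$. For $\psi=(-t)^\sigma\Psi$ it becomes
\begin{equation}\label{lin}
P\Psi:=\rho D\big(c^{-2}(D-\sigma)\Psi\big)-\dv(\rho\nabla\Psi)=0 .
\end{equation}
The mass equation for the profile is $\dv(\rho V)=m\rho$. Therefore
\begin{equation}\label{split}
P=\cL-a\varpi D-\sigma\rho V\cdot\nabla c^{-2},\qquad
\cL\Psi=\partial_\tau(\varpi D\Psi)+\dv(\varpi V D\Psi)-\dv(\rho\nabla\Psi),
\end{equation}
where $\cL$ is formally symmetric and the last term of $P$ has order zero.

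Let $X^k$ be the space of pairs in $H^k\times H^{k-1}$ supported in $B$, with norm $\|\cdot\|_k$. Since $V>c$ for $r>1$, solving \eqref{lin} backward preserves supports in $B$. We denote by $S(T)$, $T\ge0$, the resulting $C_0$-semigroup on $X^k$, which sends data at $\tau=0$ to data at $\tau=-T$.

We treat two nonlinear situations at once. Let $\Phi^1,\Phi^2$ be solutions of class $H^{k+1}$ on a time interval times $B$, written in the similarity variables of an exponent $\beta$. We call $\Psi=\Phi^1-\Phi^2$ {\it $\delta$-admissible} if
\[
\sup_\tau\|\Phi^i(\tau)-\Phi_\beta\|_{5,B}\le\delta\quad(i=1,2),\qquad
|\beta-\bar\beta|+\|\Phi_\beta-\Phi_{\bar\beta}\|_{C^{k+2}(B)}\le\delta,
\]
and one of the following holds:
\begin{enumerate}
\item[(a)] $k\ge5$, $\bar\beta\in I_k$, and $\Phi^2=\Phi_\beta$;
\item[(b)] $k=4$ and $\bar\beta\in I$.
\end{enumerate}
In both cases $(2k-1)\mu<a$. We write $W=\chi\Psi$, and let $M$ be the supremum of $\|\Psi(\tau)\|_{k,A}$ over the time interval. Constants may depend on $k$ and $\bar\beta$, and $\delta$ is always small.

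Subtracting the equations for $\Phi^1$ and $\Phi^2$ gives
\[
(P+Q)\Psi=0,\qquad Q=q_2\partial^2+q_1\partial+q_0 .
\]
Here $q_2$ involves at most first derivatives of $\Phi^1$, while $q_1,q_0$ involve at most first derivatives of $\Phi^1$ and second derivatives of $\Phi^2$. All three vanish when $\beta=\bar\beta$ and $\Phi^1=\Phi^2=\Phi_{\bar\beta}$. The equations express higher $\tau$-derivatives through spatial derivatives of the Cauchy data. For $\Omega=A$ or $B$, we thus have $\|q_2\|_{C^1}\le C\delta$ and
\begin{equation}\label{prod}
\|\partial^j\Psi\|_{L^2(\Omega)}\le C\|\Psi\|_{k,\Omega},\qquad
\|\partial^iq_\nu\,\partial^j\Psi\|_{L^2(\Omega)}\le C\delta\|\Psi\|_{k,\Omega}
\end{equation}
at each time, whenever $i\le k-1$, $j\le k$ and $i+j\le k-1+\nu$. In case (a) these are the Gagliardo--Nirenberg--Moser inequalities, since derivatives of $\Psi$ of order at most two are $O(\delta)$ in $L^\infty$. In case (b), one factor in each product can be put in $H^2\subset L^\infty$. Note that no smallness of the $H^k$ norm is needed when $k>5$.

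\begin{lemma}\label{l:std}
If $\Psi$ is $\delta$-admissible on $[-T,0]$, then $G:=(P+Q)W$ satisfies $\|\partial^jG(\tau)\|_{L^2}\le CM$ for $j\le k-1$. Moreover, for $-T\le\tau\le\tau'\le0$,
\begin{align}
\|W(\tau)\|_k&\le Ce^{s_0(\tau'-\tau)}\big(\|W(\tau')\|_k+M\big),\label{crude}\\
\|W(\tau)-S(-\tau)W(0)\|_{k-1}&\le C_T\big(\delta\|W(0)\|_k+M\big),\label{error}
\end{align}
with $C,s_0>0$ independent of $T$.
\end{lemma}

\begin{proof}
The function $G=[P+Q,\chi]\Psi$ is of first order in $\Psi$ and supported in $A$, so its bound follows from \eqref{prod}. For \eqref{crude}, differentiate $(P+Q)W=G$ up to $k-1$ times, apply the basic energy estimate, and bound the commutators by \eqref{prod}. For \eqref{error}, apply the energy estimate for $P$ to $PW=G-QW$, whose right side is bounded in $H^{k-2}$ by $C(M+\delta\|W\|_k)$.
\end{proof}

Next, we construct the multiplier. Let $(\omega,\xi)$ be dual to $(\tau,y)$. The principal symbol of $\cL$ is $-p$, where
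\[
p=\varpi\big((\omega+V\cdot\xi)^2-c^2|\xi|^2\big).
\]
The characteristic set is $\Sigma\cup(-\Sigma)$, with $\Sigma=\{\omega=c|\xi|-V\cdot\xi,\ \xi\neq0\}$. A dot denotes the $\tau$-derivative along bicharacteristics in $\Sigma$:
\[
\dot y=V-c\,\xi/|\xi|,\qquad \dot\xi=\nabla_y(c|\xi|-V\cdot\xi),\qquad \dot\omega=0 .
\]

\begin{lemma}\label{l:mult}
For every $\mu'>\mu$ there is a vector field $N$ on $\R\times B$, with $C^{k+1}$ coefficients independent of $\tau$, such that $n:=\langle N,(\omega,\xi)\rangle$ satisfies $n>0$ and $\dot n+\mu'n>0$ on $\Sigma$.
\end{lemma}

\begin{proof}
On $\Sigma$, the fields $\partial_\tau$ and $D$ correspond to $\omega$ and $n_1=c|\xi|$. Over $r\le1$ we have $\omega\ge0$ by (P3), with equality only where $r=1$ and $\xi=|\xi|y$. At such points $\dot y=0$ and $\dot n_1=-\mu n_1$. By homogeneity and compactness, for small $\eta>0$ the function $n_0=\omega+\eta n_1$ therefore satisfies
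\[
n_0>0,\qquad \dot n_0+\mu'n_0=\mu'\omega+\eta(\dot n_1+\mu'n_1)>0
\]
over $r\le1$, and hence over $r\le1+3\eta'$ for some small $\eta'>0$.

Take $N=e^{\psi(r)}(\chi_1(r)\partial_\tau+\eta D)$. Here $0\le\chi_1\le1$ equals $1$ for $r\le1+2\eta'$ and $0$ for $r\ge1+3\eta'$, and $\psi$ is nondecreasing and vanishes for $r\le1+\eta'$. Then $n>0$ everywhere. Since $\dot r\ge V-c>0$ for $r>1$, the weight contributes $\psi'\dot r\,n\ge0$ to $\dot n$. The desired inequality thus persists for $r\le1+2\eta'$, and holds for $1+2\eta'\le r\le3$ once $\psi'$ is large enough there.
\end{proof}

Fix $\mu'>\mu$ and $\alpha_1>0$ with $(2k-1)\mu'<a-2\alpha_1$, and the corresponding $N$. Fix also a smooth $\vartheta:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $T\ge3$ define a weight by
\[
\theta(0)=0,\qquad \theta'(\tau)=-\alpha_1+2(\alpha_1+s_0)\vartheta(\tau+T),
\]
so that
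\begin{equation}\label{weight}
\theta=\alpha_1|\tau|\ \hbox{ on }[-T,0],\qquad e^\theta\le Ce^{-2s_0T}\ \hbox{ on }[-2T,-2T+1].
\end{equation}
By \eqref{split}, the operator $P_\theta=e^\theta Pe^{-\theta}$ equals $\cL-(a+2\theta')\varpi D$ up to terms of order zero. In the next lemma, norms and inner products are taken over space-time.

\begin{lemma}\label{l:gard}
There is $C$, independent of $T$, such that every real $U\in H^{k+1}(\R^{1+d})$ with compact support in $\R\times B$ satisfies
\begin{equation}\label{gard}
\|U\|_{H^k}^2\le C\Big(|\langle N^{k-1}P_\theta U,N^kU\rangle|+\|P_\theta U\|_{H^{k-2}}^2+\|U\|_{H^{k-1}}^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $Y=N^{k-1}U$. Up to errors $O(\|U\|_{H^k}\|U\|_{H^{k-1}})$, the pairing in \eqref{gard} equals
\[
\tfrac12\langle[\cL,N]Y,Y\rangle-\tfrac12\langle(\dv N)\cL Y,Y\rangle
+(k-1)\langle[N,\cL]N^{k-2}U,N^kU\rangle-\langle(a+2\theta')\varpi DY,NY\rangle .
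\]
After one integration by parts in the first two terms, and up to errors of the same kind, this is a quadratic form in $\partial^kU$ with uniformly Lipschitz coefficients. On $\Sigma$, the principal symbol of $[\cL,N]$ is $-\{p,n\}=-2\varpi c|\xi|\dot n$, and the second term does not contribute. The symbol of the form on $\Sigma$ is therefore
\[
-\varpi c|\xi|\,n^{2k-2}\big((2k-1)\dot n+(a+2\theta')n\big).
\]
It is strictly negative by Lemma \ref{l:mult}, since $\theta'\ge-\alpha_1$. Being even, it is also negative on $-\Sigma$. Hence the negative of this symbol, plus a large multiple of $p^2(\omega^2+|\xi|^2)^{k-2}$, is elliptic of order $2k$, uniformly on $\R\times B$ and in $T$. Now apply G\aa rding's inequality.
\end{proof}

\begin{proposition}\label{p:damp}
There is $C_1$ such that for every $T\ge3$ there are $\delta,C_T>0$ for which
\begin{equation}\label{damp}
\|W(-T)\|_k\le C_1e^{-\alpha_1T}\|W(0)\|_k+C_T\big(\|W(0)\|_{k-1}+M\big)
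\end{equation}
whenever $\Psi$ is $\delta$-admissible on $[-2T,0]$. The same bound holds, with $M=0$, for backward solutions $W$ of \eqref{lin} with data in $X^k$.
\end{proposition}

\begin{proof}
Let $\zeta(\tau)$ be supported in $(-2T,0)$ and equal to $1$ on $[-2T+1,-1]$, with derivatives bounded independently of $T$. We apply Lemma \ref{l:gard} to $U=e^\theta\zeta W$, for which
\[
P_\theta U=F-e^\theta Q(\zeta W),\qquad F=e^\theta\zeta G+e^\theta[P+Q,\zeta]W .
\]
The commutator is of first order and supported in the two end intervals. By Lemma \ref{l:std} and \eqref{weight},
\[
\|F\|_{H^{k-1}}\le C\|W(0)\|_k+C_TM .
\]

Consider the contribution of $Q$ to \eqref{gard}. The only term with $k+1$ derivatives on $U$ is $\langle q_2\partial^2Y,NY\rangle$, where $Y=N^{k-1}U$. Since $q_2$ is a real symmetric matrix, integration by parts bounds it by $C\|q_2\|_{C^1}\|Y\|_{H^1}^2$. All remaining terms are covered by \eqref{prod}. By \eqref{crude}, the total contribution is at most $C_T\delta(\|W(0)\|_k+M)^2$.

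Finally, \eqref{error} and the equation give $\|U\|_{H^{k-1}}\le C_T(\|W(0)\|_{k-1}+\delta\|W(0)\|_k+M)$. Altogether,
\[
\|U\|_{H^k}\le(C+C_T\sqrt\delta)\|W(0)\|_k+C_T\big(\|W(0)\|_{k-1}+M\big).
\]
Averaging \eqref{crude} over $\tau'\in[-T,-T+1]$ gives $e^{\alpha_1T}\|W(-T)\|_k\le C\|U\|_{H^k}+C_TM$, and \eqref{damp} follows for small $\delta$. For \eqref{lin} the same proof applies with $Q=G=0$, first for data in $X^{k+1}$ and then by density.
\end{proof}

\section{Backward stability of the profiles}\label{s:stab}

We now remove the lower-order term from \eqref{damp}. The first step is to rule out modes that fail to decay in the past.

\begin{lemma}\label{l:modes}
If $\Re\lambda\le0$ and $e^{\lambda\tau}F(y)$ solves \eqref{lin}, with $F\in H^4(\R^d)$ of compact support, then $F=0$.
\end{lemma}

\begin{proof}
If the outer radius of the support exceeded $1$, it would strictly decrease backward in time, because $V>c$ there. Thus $F\in C^2$ vanishes for $r\ge1$. By projection, we may assume that $F=f(r)Y$, with $Y$ a spherical harmonic of eigenvalue $\kappa\ge0$.

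Put $b=m-\sigma$ and $\nu=\lambda-\sigma$. The function $\psi=e^{\nu\tau}F$ solves the Euler--Lagrange equation of the density $e^{-b\tau}\rho\big(c^{-2}(D\psi)^2-|\nabla\psi|^2\big)$. For $r<1$ let
\[
r_*=\int_0^r\frac{V\,dr}{c^2-V^2}=-\frac{\log(1-r)}{2\mu}+O(1).
\]
With $\tau+r_*$ as time variable the density has no cross term. Setting $h=e^{-\nu r_*}f$ and $H=\rho r^{d-1}e^{br_*}$, we find
\begin{equation}\label{ode}
\nu(\nu-b)\frac{Hh}{c^2-V^2}-\Big(H\Big(1-\frac{V^2}{c^2}\Big)h'\Big)'+\frac{\kappa Hh}{r^2}=0 .
\end{equation}
In the variable $r_*$, this equation converges exponentially, as $r_*\to\infty$, to
\[
\partial_{r_*}^2h+b\,\partial_{r_*}h-\nu(\nu-b)h=0 .
\]
The characteristic roots are $-\nu$ and $\nu-b$; the first exceeds the second in real part by $a-2\Re\lambda>0$. By Levinson's theorem there is a basis of solutions with the corresponding exponential asymptotics. Since $f(1)=0$, the first does not occur, and so $|h|+|\partial_{r_*}h|=O(e^{(\Re\nu-b)r_*})$. It follows that
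\[
H(1-V^2/c^2)\,h'\bar h=O\big(e^{(2\Re\lambda-a)r_*}\big)\to0\qquad(r\to1).
\]
This expression also vanishes at $r=0$. Multiplying \eqref{ode} by $\bar h$ and integrating, we get
\[
(\sigma-\lambda)(m-\lambda)\int_0^1\frac{H|h|^2}{c^2-V^2}\,dr
+\int_0^1H\Big(\Big(1-\frac{V^2}{c^2}\Big)|h'|^2+\frac{\kappa|h|^2}{r^2}\Big)dr=0,
\]
with convergent integrals. Both $\sigma-\lambda$ and $m-\lambda$ have positive real part, so their product is not in $(-\infty,0]$. Hence $h=0$.
\end{proof}

\begin{lemma}\label{l:decay}
There are $C,\alpha_0>0$ such that $\|S(T)\|_{X^k\to X^k}\le Ce^{-\alpha_0T}$ for all $T\ge0$.
\end{lemma}

\begin{proof}
We complexify $X^k$. For a fixed large $T$, Proposition \ref{p:damp} gives $\|S(T)U\|_k\le\frac12\|U\|_k+C\|U\|_{k-1}$. The embedding $X^k\subset X^{k-1}$ is compact, so $z-S(T)$ has closed range and finite-dimensional kernel for $|z|>1/2$. It is invertible for large $|z|$, and so has index zero throughout that region. Any spectral point with $|z|\ge1$ is therefore an eigenvalue, with a finite-dimensional eigenspace invariant under the semigroup. This eigenspace would contain a mode $e^{\lambda\tau}F$ with $|e^{-\lambda T}|\ge1$, contrary to Lemma \ref{l:modes}. Thus $S(T)$ has spectral radius less than one.
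\end{proof}

\begin{proposition}\label{p:stab}
There are $\delta,\alpha,C>0$ such that every $\Psi$ that is $\delta$-admissible on an interval $[\tau,\tau_+]$, of any length, satisfies
\begin{equation}\label{stab}
\|\Psi(\tau)\|_{k,B}\le Ce^{-\alpha(\tau_+-\tau)}\|\Psi(\tau_+)\|_{k,B}
+C\sup_{\tau\le\tau'\le\tau_+}e^{-\alpha(\tau'-\tau)}\|\Psi(\tau')\|_{k,A}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $T\geq3$ with $C_1e^{-\alpha_1T}\le1/2$. Suppose first that $\Psi$ is admissible on $[-(n+1)T,0]$, and write $W_j=W(-jT)$. For $j<n$, estimates \eqref{damp} and \eqref{error} and Lemma \ref{l:decay} give
\[
\|W_{j+1}\|_k\le\tfrac12\|W_j\|_k+Ce^{-\alpha_0jT}\|W_0\|_k+C_n\big(\delta\|W_0\|_k+M\big),
\]
where $C$ is independent of $n$. Choosing first $n$ large and then $\delta$ small, we obtain $\|W_n\|_k\le\frac12\|W_0\|_k+CM$.

In general, iterate this inequality in steps of length $nT$, starting from $\tau_+$, and use \eqref{crude} on the remaining interval of length less than $(n+1)T$. Summing the geometric series yields \eqref{stab} for any $0<\alpha<(\log2)/(nT)$.
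\end{proof}

By (P2), the constants in Proposition \ref{p:stab} serve for all $\beta$ near $\bar\beta$. From now on, constants may depend on $\beta$, but are chosen {\it locally uniformly}, that is, uniformly for $\beta$ in compact subsets of $I$ or of $I_k$, as the case may be.

\section{Proof of the main results}\label{s:proof}

We first control the region outside the sonic cone, which supplies the last term in \eqref{stab}. Let $Z=[-1,0]\times A$.

\begin{lemma}\label{l:ext}
For $\beta\in I$ there are a compact annulus $K=K(\beta)\subset\R^d\setminus\{0\}$ and $\eta>0$, locally uniform in $\beta$, such that the following holds. If $f$ is smooth and $|f-f_\beta|_{5,K}\le\eta$, then the data $f|_K$ at $t=0$ determine a smooth solution on a neighborhood of $Z$ in $[-1,0]\times\R^d$, and
\[
\sup_{-1\le t\le0}|(\vp-\vp_\beta)[t]|_{k,A}\le C_k|f-f_\beta|_{k,K}\qquad\hbox{for all }k\ge5 .
\]
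\end{lemma}

\begin{proof}
Along an incoming radial characteristic of $\vp_\beta$ in $r>1$ we have $\dot r=V-c>0$. By (P1), $(V-c)/r=\beta+O(r^{-1/\beta})$ for large $r$. Thus $|x|=re^{-\beta\tau}$ has a positive limit at $t=0$. These characteristics are rescalings of one another and foliate the exterior of the sonic cone, so one of them passes strictly between the cone and $Z$. Tilt it slightly to make it spacelike, and add a spacelike outer boundary far away. We obtain a compact domain of determinacy in $-1\le t\le0$ that contains $Z$, avoids the cone, and meets $t=0$ in an annulus $K$. The same domain serves for nearby $\beta$. Since $\vp_\beta$ is smooth there, the claim follows from the local theory and the finite-time energy estimate for $\vp-\vp_\beta$.
\end{proof}

A {\it schedule} is a piecewise constant function $\beta(\tau)\in I$, defined on $[0,\infty)$ or on $\R$, together with a locally finite division into intervals of constancy, which we call {\it legs}. Put
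\[
L(\tau)=\exp\Big(-\int_0^\tau\beta\Big),\qquad \cR_\tau=\cR_{e^{-\tau},L(\tau)} .
\]
For a solution $\vp$ with final data $f\in C^\infty(\R^d\setminus\{0\})$, define
\[
g_k(\tau)=|\cR_\tau f-f_{\beta(\tau)}|_{k,K(\beta(\tau))},\qquad
e_k(\tau)=|(\cR_\tau\vp-\vp_{\beta(\tau)})[-1]|_{k,B}.
\]
At a junction of two legs these quantities have two values, one for each leg. Within a leg, after a fixed rescaling of $\vp$, the quantity $e_k(\tau)$ is equivalent to $\|\Phi(\tau)-\Phi_\beta\|_{k,B}$.

If $g_5(\tau)\le\eta(\beta(\tau))$ for all $\tau$, then the solutions given by Lemma \ref{l:ext} agree on overlaps, by uniqueness. They define an {\it exterior solution} on the union of the sets
\[
Z_\tau=\{-e^{-\tau}\le t\le0,\ 2L(\tau)\le|x|\le3L(\tau)\}.
\]
At time $t=-e^{-\tau}$ this union consists of all points with $2L(\tau)\le|x|\le3\sup L$. What remains to be filled in is the {\it core} $|x|\le2L(\tau)$.

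\begin{lemma}\label{l:leg}
There are locally uniform $\delta,\alpha,C>0$ such that, after decreasing $\eta$, the following holds. Assume that $g_5\le\eta$ everywhere, and that the exterior solution has been extended to the core for $\tau\ge\tau_+$ as a solution of class $H^{n+1}$, $n\ge5$. Let $[\tau_-,\tau_+]$ lie in a leg of exponent $\beta$, and let $e_5(\tau_+)\le\eta$. Then the solution extends in the same class to $\tau\ge\tau_-$. On $[\tau_-,\tau_+]$ it satisfies $e_5\le\delta$ and, for $k=5$ and $\tau\le\tau_1$,
\begin{equation}\label{leg}
e_k(\tau)\le Ce^{-\alpha(\tau_1-\tau)}e_k(\tau_1)+C\sup_{\tau\le\tau'\le\tau_1}e^{-\alpha(\tau'-\tau)}g_k(\tau').
\end{equation}
If $5<k\le n$ and $\beta\in I_k$, then \eqref{leg} holds, with constants depending on $k$, provided that $e_5$ stays below a threshold $\delta_k(\beta)>0$ on $[\tau,\tau_1]$.
\end{lemma}

\begin{proof}
Choose $\delta$ so that, when $e_5\le\delta$, Proposition \ref{p:stab} applies with $k=4$ and $k=5$. We also require that the rescaled sound speed on $B$, and the rescaled speed at $r=1$, then lie within a factor two of those of $\vp_\beta$, and that $r=2$ remain supersonic. Estimate \eqref{leg} follows from \eqref{stab} and Lemma \ref{l:ext} as long as $e_5\le\delta$, respectively $e_5\le\delta_k$.

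Given the solution on $r\le3$ at some time, local existence continues it backward on $r\le5/2$ for a short time. Since $r=2$ is supersonic, the continuation on $2\le r\le5/2$ depends only on data in $A$, and so agrees with the exterior solution. If $2C\eta<\delta$, then \eqref{leg} keeps $e_5$ strictly below $\delta$. A continuity argument and the continuation estimate complete the proof.
\end{proof}

The process can be started whenever the schedule is eventually constant and $f$ coincides near $x=0$ with the corresponding rescaling of $f_\beta$. For large $\tau$ we then fill in the core with the same rescaling of $\vp_\beta$, so that $e_k=0$. If $\beta\in I_n$, this gives a solution of class $H^{n+1}$, by (P2).

\begin{proof}[Proof of Theorem \ref{t:final}]
Use the constant schedule on $\R$. For any $0<L''<L'\le\infty$, the truncated data
\begin{equation}\label{trunc}
f_\beta+\big(\chi(x/L')-\chi(x/L'')\big)(f-f_\beta)
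\end{equation}
satisfy $g_k\le C[f-f_\beta]_k$ for all $\tau$. We take $\eps_k(\beta)$ so small that this implies $g_5\le\eta$.

Let $L'=\infty$. By Lemma \ref{l:leg}, the data \eqref{trunc} are attained by a solution defined for all $\tau\in\R$, with $e_5\le C\eps$. After decreasing $\eps$, we may use \eqref{leg} at order $k$, which gives $e_k\le C[f-f_\beta]_k$. Now let $L''\to0$. On each $Z_\tau$ the exterior solution is eventually independent of $L''$, and in the core a subsequence converges in $C^2_{\rm loc}$. The limit $\vp^f$ has the stated bounds, and is of class $H^k$ by the local theory.

A second solution as in the statement agrees with $\vp^f$ for $r\ge2$, by Lemma \ref{l:ext}. Apply \eqref{stab}, in case (b), to the difference. The last term vanishes, and letting $\tau_+\to\infty$ shows that the difference is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:shapes}]
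By uniqueness, for small $[f-f_\beta]_k$, a composition of an orthogonal map and a scaling $\cR_{e^{-\tau},e^{-\beta\tau}}$ fixes $\vp^f$ if and only if it fixes $f$. Take
\[
f=f_\beta+\eps'\big(|x|^{2-1/\beta}h(\log|x|,\hat x),\,0\big),\qquad \hat x=x/|x|,
\]
with $\eps'\ne0$ small. The scaling acts by shifting the first argument of $h(s,\hat x)$ by $-\beta\tau$. For (i), let $h=h(\hat x)$ be smooth with no symmetry. For (ii), let $h=\cos(\kappa s)h_0(\hat x)$, with $h_0\not\equiv0$ and $\kappa>0$; the minimal period is $2\pi/(\kappa\beta)$. For (iii), let $h=\Re\big(e^{i\kappa s}(\hat x_1+i\hat x_2)\big)$ with $\kappa\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Add to the given list the pairs $(\beta,f_\beta)$ with $\beta\in I$ rational. Relabel the list as $(\beta^j,f^j)$, $j\ge5$, in such a way that each pair occurs infinitely often. The set of blow-up limits is closed in $C^2_{\rm loc}$, so by (P2) assertion (ii) will follow from (iii).

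\medskip\noindent{\bf Step 1. Final data associated with a schedule.}
Consider a schedule on $[0,\infty)$ with legs $[\tau_l,\tau_{l+1}]$, $l\ge0$. On the $l$-th leg, $F_l=\cR_\tau^{-1}f_{\beta(\tau)}$ does not depend on $\tau$. With $\chi_0=1$ and $\chi_l=\chi(x/L(\tau_l))$ for $l\ge1$, put
\[
f=\sum_{l\ge0}(\chi_l-\chi_{l+1})F_l .
\]
A leg of exponent $\beta^j$ may in addition carry a {\it window} $[\tau^\circ-j,\tau^\circ+j]$. In that case we add to $f$ the term
\[
\big(\chi(x/L(\tau^\circ-j))-\chi(x/L(\tau^\circ+j))\big)\,\cR_{\tau^\circ}^{-1}(f^j-f_{\beta^j}).
\]

We claim that for each compact $J\subset I$ there are $\varsigma_J,N_J>0$ with the following property. Suppose that at every junction, for some such $J$, the two exponents lie in $J$ and differ by at most $\varsigma_J$, and all windows and all other ends of legs are at distance at least $N_J$. Then $g_5\le\eta$ everywhere, and the condition $e_5\le\eta$ at the later end of a leg implies the same condition at the later end of the preceding leg.

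Indeed, $g_k(\tau)$ vanishes unless $\tau$ is within a locally uniform distance of a junction or a window. Near a window, $g_5\le\eta$ by the choice of $\eps_5$ made after \eqref{trunc}. Near a junction between $\beta$ and $\beta'$, the quantity $g_5$ is bounded by a constant times the norm of $f_\beta-f_{\beta'}$ on a fixed annulus, which tends to zero with $\varsigma_J$ by (P1). By \eqref{leg}, the value of $e_5$ at the earlier end of a leg is therefore as small as we please if $N_J$ is large and $\varsigma_J$ is small. Passing to the preceding leg changes $e_5$ by at most $|(\vp_\beta-\vp_{\beta'})[-1]|_{5,B}$, which is small by (P2). Since $\eta$ is bounded below on $J$, the claim follows.

\medskip\noindent{\bf Step 2. The schedule.}
Choose $b_j\in I_j$, $j\ge5$, with $b_j\to\beta_*$. The schedule is a succession of stages $j=5,6,\dots$. Stage $j$ begins with a {\it pause}, which is a single leg of exponent $b_j$ and length $T_j$. This is followed by an {\it excursion}: finitely many legs leading from $b_j$ to $\beta^j$, then a leg of exponent $\beta^j$ carrying the $j$-th window, then finitely many legs leading to $b_{j+1}$.

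Fix all excursions so that they meet the requirements of Step 1, with $J$ a compact interval containing $b_j$, $\beta^j$ and $b_{j+1}$. Let $E_j$ be the total length of the $j$-th excursion. Only the $T_j$ remain free, and we shall impose only lower bounds on them, beginning with those from Step 1.

Let $\vp^{(n)}$ be the solution associated with the schedule in which $T_n$ is replaced by $\infty$. By Step 1 and Lemma \ref{l:leg}, it exists for all $\tau\ge0$, is of class $H^{n+1}$, and satisfies $e_5\le\delta(\beta(\tau))$.

\medskip\noindent{\bf Step 3. Uniform bounds of every order.}
There is $d_j$, depending only on $b_j$, such that all $g_k$ vanish at the points of the $j$-th pause lying at distance at least $d_j$ from its ends. Denote this set of points by $[p_j,p_j']$. We claim that, if the $T_j$ are large enough, then
\begin{equation}\label{check}
e_j(p_j)\le1\quad\hbox{for }\vp^{(n)},\quad\hbox{whenever }n\ge j\ge5 .
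\end{equation}
We argue by downward induction on $j$. For $j=n$, we have $e_5(p_n)=0$ by \eqref{leg}, and so $e_n(p_n)=0$.

Suppose that \eqref{check} holds with $j+1$ in place of $j$. The length of $[p_j',p_{j+1}]$, the exponents on this interval, and the rescaled data $\cR_\tau f|_K$ there are all independent of $n$ and of the lengths of the pauses. Lemma \ref{l:ext} therefore bounds the rescaled solution on $A$ in every Sobolev norm, while $e_5\le\delta$ bounds its $C^2$ norm on $B$ and keeps $c$ away from zero. Apply the continuation estimate, localized by $\chi$, to the solution itself; this requires no regularity of the intermediate profiles. We obtain
\[
e_j(p_j')\le M_j,
\]
with $M_j$ independent of $n$ and of all the $T_i$.

On $[p_j,p_j']$, estimate \eqref{leg} gives $e_5(\tau)\le Ce^{-\alpha(p_j'-\tau)}$. Hence $e_5\le\delta_j(b_j)$ on $[p_j,p_j'-d_j']$, for some $d_j'$ depending only on $j$. Using the continuation estimate once more, we get $e_j(p_j'-d_j')\le M_j'$, with $M_j'$ again independent of $n$ and of the $T_i$. Since $b_j\in I_j$, we may now apply \eqref{leg} at order $j$:
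\[
e_j(p_j)\le C_jM_j'\,e^{-\alpha_j(T_j-2d_j-d_j')},\qquad \alpha_j>0.
\]
This is at most $1$ as soon as $T_j$ exceeds a bound that depends only on $j$, proving \eqref{check}.

Starting from $p_j$, the continuation estimate bounds $\vp^{(n)}$ in class $H^j$ for $0\le\tau\le p_j$, uniformly in $n\ge j$. On each $Z_\tau$, the exterior solution is eventually independent of $n$. A diagonal subsequence thus converges to a solution $\vp$ with final data $f$ that is $C^\infty$ on $\{-1\le t\le0,\ |x|\le3\}\setminus\{(0,0)\}$ and satisfies $e_5\le\delta$.

Only the values of $f$ in a bounded set have been used. Outside a ball containing that set, we modify $f$ radially by cutting off $f_0$ to zero and interpolating $c$ to $1$ through positive values. For $t_0$ small, local existence and uniqueness then extend $\vp$ to $[-t_0,0]\times\{|x|\ge2\}$, with $(\rho,u)=(1,0)$ for large $|x|$. If all $f^j$ are radial, so is every solution in this construction.

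\medskip\noindent{\bf Step 4. Blow-up limits.}
Fix a pair $(\beta,\tilde f)$ from the list. Let $j\to\infty$ through the indices at which it occurs, and let $\tau_j^\circ$ be the center of the $j$-th window. We compare $\cR_{\tau_j^\circ}\vp$ with $\vp^{\tilde f}$ in the similarity variables of $\beta$. For $|\tau|\le j$, both lie in the neighborhood of $\Phi_\beta$ in which Proposition \ref{p:stab} applies. By the definition of a window and Lemma \ref{l:ext}, they coincide on the sets $Z_\tau$ of the constant schedule $\beta$ for $|\tau|\le j-C$. By \eqref{stab} in case (b), their difference satisfies
\[
\|\Psi(\tau)\|_{4,B}\le Ce^{-\alpha(j-\tau)},\qquad |\tau|\le j-C .
\]
Sobolev embedding and the equation now show that $\cR_{\tau_j^\circ}\vp\to\vp^{\tilde f}$ in $C^2_{\rm loc}((-\infty,0)\times\R^d)$. This proves (iii).

\medskip\noindent{\bf Step 5. The rate.}
The function $e^\tau L(\tau)$ is increasing. The bound $e_5\le\delta$ and Lemma \ref{l:ext} therefore provide constants $K_j\ge1$, independent of the $T_i$, such that for $\tau$ in stage $j$ and $t=-e^{-\tau}\ge-t_0$, each of $c(t,0)$, $\|c(t)\|_{L^\infty}$ and $\|u(t)\|_{L^\infty}$ lies between $K_j^{-1}e^\tau L(\tau)$ and $K_je^\tau L(\tau)$. Our last requirement on the pauses is
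\[
T_{j-1}\ge j\,(E_5+\dots+E_j+\log K_j),\qquad j\ge6 .
\]
Then $\log K_j=o(\tau)$ in stage $j$, and the excursions occupy a portion $o(\tau)$ of $[0,\tau]$. Since $b_j\to\beta_*$, we conclude that $\log L(\tau)=-(\beta_*+o(1))\tau$, which proves (i).
\end{proof}

\appendix
\section{Phase-plane computations for the radial profiles}\label{s:app}

We prove Proposition \ref{p:prof}, using Guderley's phase plane as in \cite{MRRS1}. At $t=-1$ write $u=-wy$ and $c=sr$, and let $z=\log r$. Put
\[
v=\beta-w,\qquad w_e=\ell(1-\beta)/d,\qquad F=\ell-(\ell+d)w,\qquad \Theta=v^2-s^2,
\]
so that $V=vr$ and $m=d(\beta-w_e)$. For radial self-similar flows, \eqref{euler} reduces to
\begin{equation}\label{plane}
\Theta\,\frac{dw}{dz}=E_1,\qquad \Theta\,\frac{ds}{dz}=\frac{s}{\ell}E_2,
\end{equation}
where
\[
E_1=d\,s^2(w-w_e)-vw(1-w),\qquad E_2=\ell s^2-w(1-w)-vF .
\]
The potential is recovered from $\sigma\Phi_\beta=\frac\ell2c^2+\beta y\cdot u+\frac12|u|^2$. We note the identities
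\begin{equation}\label{ident}
E_1=vE_2+\Theta F,\qquad E_2|_{s=v}=q(w):=d\,v(w-w_e)-w(1-w).
\end{equation}

\subsection{The sonic point}
The function $q$ is a concave quadratic, and $\partial_\beta q>0$ for $w_e<w<\beta$. At $\beta=\beta_*$ it has a root $w_*\in(w_e,\beta_*)$, as follows. If $\ell\le d$, then
\[
w_*=\frac{\ell}{\ell+d},\qquad F(w_*)=0,\qquad q'(w_*)=\frac{(d-\ell)(\sqrt d-1)}{\ell+d}\ge0 .
\]
If $\ell>d$, then
\[
w_*=\frac{\ell+\sqrt\ell}{\ell+2\sqrt\ell+d},\qquad F(w_*)>0,\qquad q=-(d-1)(w-w_*)^2 .
\]
From now on, $\beta-\beta_*$ is small and positive. Then $q(w_*)>0$, so $q$ has a simple smaller root $w_0\in(w_e,w_*)$, which tends to $w_*$ as $\beta\to\beta_*$. Both $q'(w_0)$ and $F(w_0)$ are positive, and their product tends to zero. Also $m>0$. Put $s_0=\beta-w_0$ and $\mathsf P=(w_0,s_0)$.

For $w>w_e$, up to and slightly beyond $w_0$, define $s_i(w)>0$ by $E_i(w,s_i)=0$. Then $E_i$ has the sign of $s-s_i$, and \eqref{ident} gives
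\[
\ell(v^2-s_2^2)=q,\qquad d\,(w-w_e)(s_2^2-s_1^2)=qF/\ell .
\]
Hence $v<s_2<s_1$ on $(w_e,w_0)$, the order is reversed just beyond $w_0$, and $s_1'<s_2'<-1$ at $w_0$. Since $s_2^2$ is a convex quadratic, $s_2$ is decreasing on all of $(w_e,w_0]$.

The Jacobian of the vector field $(E_1,sE_2/\ell)$ at $\mathsf P$ has rows
\[
2d\,s_0(w_0-w_e)\,(-s_1',1),\qquad 2s_0^2\,(-s_2',1).
\]
Its entries are positive, and its determinant is $2s_0^2q'(w_0)F(w_0)/\ell>0$. So $\mathsf P$ is a node, with eigenvalues $0<\lambda_-<\lambda_+$. Moreover $\lambda_+\ge s_0^2$, whereas $\lambda_-\to0$ as $\beta\to\beta_*$. The strong eigendirection has positive slope. The weak one has negative slope, which by the second row is less than $s_2'<-1$; it is therefore transversal to the sonic line $s=v$.

\subsection{The interior orbit}
In the variables $(w,s^{-2})$, system \eqref{plane} is analytic near $(w_e,0)$, which is a saddle with eigenvalues $-d$ and $2$. On its unstable manifold, $w$ and $s^{-2}$ are analytic functions of $e^{2z}=r^2$. This gives a flow that is smooth at $y=0$, with $c(0)>0$, and along which
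\[
w-w_e\sim\frac{vw(1-w)}{(d+2)s^2}.
\]
The orbit thus starts in the region $\{w_e<w<w_0,\ s_2<s<s_1\}$, where $\Theta<0$, $w$ increases and $s$ decreases. On $s=s_1$ the flow points straight down, and on the decreasing curve $s=s_2$ it points to the right. The orbit therefore stays in the region and tends to $\mathsf P$, necessarily along the weak direction. Along it, $0<v<s$.

\subsection{The exterior orbit}
Consider the orbit through $(w_0,s_0-\epsilon)$, where $\epsilon>0$ is small and depends continuously on $\beta$. Near $\mathsf P$, the sector $\{w\ge w_0,\ s\le s_2(w)\}$ is backward invariant, satisfies $\Theta>0$ away from its vertex, and does not contain the strong direction. Hence the orbit leaves $\mathsf P$ along the weak direction, on the side opposite to the interior orbit.

Forward in $z$, the orbit enters $\{w<w_0,\ 0<s<s_0\}$. There $s<v$ and $E_2<q<0$. Since $E_1<0$ on the side $w=w_0$, and $E_1>0$ for large negative $w$, the orbit remains in a bounded part of this region, and $s\to0$. On $s=0$ we have $dw/dz=-w(1-w)/v$, so the orbit tends to $(0,0)$.

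The linearization of \eqref{plane} at $(0,0)$ is $-\beta^{-1}{\rm Id}$. By Poincar\'e's linearization theorem, $w$ and $s$ are analytic functions of $r^{-1/\beta}=(-t)|x|^{-1/\beta}$ vanishing at zero. Since $d\log s/dz=-1/\beta+O(r^{-1/\beta})$, the function $r^{1/\beta}s$ has a positive limit. Thus $u=-wx/(-t)$ and $c=s|x|/(-t)$ extend smoothly to $t=0$, $x\ne0$, with $c>0$.

\subsection{Regularity at the sonic point}
Let $n\ge2$ be an integer with $n+1<\lambda_+/\lambda_-$. Take coordinates $(X,Y)$ at $\mathsf P$ along the weak and strong directions. After subtracting from $Y$ a polynomial in $X$ of degree at most $n+1$, the $Y$-component of $(E_1,sE_2/\ell)$ takes the form $Yh_1+X^{n+2}h_2$, with $h_1,h_2$ smooth. Put $Y=X^{n+1}U$. The $X$-component is then $Xh_0$, with $h_0$ smooth in $(X,U)$, and
\[
X\frac{dU}{dX}=\Big(\frac{h_1}{h_0}-n-1\Big)U+\frac{Xh_2}{h_0}.
\]
Along both of our orbits $Y=o(X)$, so $h_0\to\lambda_-$ and $h_1\to\lambda_+$. The coefficient of $U$ thus has a positive limit, and $U$ stays bounded as $X\to0$. The bound is locally uniform in $\beta$, because a box $\{|U|\le C,\ |X|\le X_0\}$ with $X_0$ small is invariant as $|X|$ decreases, for all nearby $\beta$.

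By the equation, all $(X\,d/dX)^jU$ are bounded as well. Hence $Y$ has $n$, and $Y/X$ has $n-1$, Lipschitz derivatives across $X=0$. By transversality, $dX/dz=Xh_0/\Theta$ is a smooth nonvanishing function of $(X,Y/X)$. So both orbits reach $\mathsf P$ at a finite value of $z$, which we normalize to be $0$. Together they form a solution $(w,s)\in C^{n,1}$, with locally uniform bounds. By continuous dependence away from $\mathsf P$ and the Arzel\`a--Ascoli theorem, it depends continuously on $\beta$ in $C^n_{\rm loc}$.

Finally, $d\Theta/dz=\lambda_-$ at $\mathsf P$, so that
\[
\mu=\frac{\lambda_-}{2s_0}\to0\qquad(\beta\to\beta_*),
\]
while $a\ge2\beta_*-1>0$. We may therefore choose a decreasing sequence $\beta_k>\beta_*$ such that $k+3<\lambda_+/\lambda_-$ and $(2k-1)\mu<a$ on $I_k$. Taking $n=k+2$, we obtain (P1)--(P4). \qed

\end{document}
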